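\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
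\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Art}{Art}

\begin{document}
\title[Smoothings of special fibers]{Special fibers of semistable families which remember their base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study over which discrete valuation rings the special fiber of a semistable family can be smoothed. We prove that every pair consisting of a singularity of finite type over $\Z$ and a function vanishing at the marked point occurs, up to smooth morphisms, as the deformation space of a $d$-semistable surface together with its smoothing parameter. As an application, for each $p$-adic field $K$ we construct a surface of general type with semistable reduction such that the special fiber of any of its regular models, over any finite extension, can be smoothed only over rings containing $\cO_K$. In particular, no base change and no birational modification turn its reduction into a degeneration of equal characteristic.
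\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a projective strictly semistable family over $\cO_K$, with special fiber $X_0$ over an algebraic closure $k$ of the residue field. By the spectral sequence of Rapoport--Zink \cite{RZ}, the validity of the weight-monodromy conjecture for $X_K$ depends only on the scheme $X_0$; see also Nakayama \cite{Nak}. One may therefore try to prove the conjecture by moving $X_0$ to another base. This raises the following problem.

\begin{prob}\label{prob}
Given $X_K$, can one find a finite extension $L/K$ and a strictly semistable model $Y$ of $X_L$, or of a variety birational to it, whose special fiber $Y_0$ has one of the following properties?
\begin{enumerate}
\item $Y_0$ is also the special fiber of a semistable family over $k[[t]]$.
\item $Y_0$ lifts to characteristic zero together with its irreducible components.
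\end{enumerate}
\end{prob}

In case (1) the conjecture holds for $Y_L$ by the theorem of Deligne \cite{Del} and Ito \cite{Ito} in equal characteristic. In case (2), with a projective lifting, it follows from Hodge theory; this is the method of the recent preprint \cite{MW}. Both answers are affirmative for varieties with good reduction. They are also affirmative for curves, because the nodes of a curve can be deformed independently and without obstruction.

Several negative results are known for a fixed special fiber. Persson--Pinkham \cite{PP} found complex surfaces which are $d$-semistable in the sense of Friedman \cite{Fri} and have no smoothing. Closest to Problem \ref{prob} are the examples of Sheng--Shentu \cite[\S4]{SS}, which are semistable families over $W(k)$ whose special fibers do not lift modulo $p^2$ together with their components. These families are blow-ups of smooth ones, so the obstruction disappears on another model. To our knowledge, an obstruction which survives every base change and every change of model has not been given.

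We show that Problem \ref{prob} has a negative answer for every $p$, in the smallest possible dimension. Much more is true: the special fiber can remember the field $K$.

\begin{thm*}[Theorem \ref{main}]
For every finite extension $K/\Q_p$ there are a finite unramified extension $K'/K$ and a projective strictly semistable family of surfaces $X/\cO_{K'}$, with ample canonical bundle, having the following property. Let $L/K'$ be finite, and let $Y_0$ be the geometric special fiber of a regular proper model over $\cO_L$ of a surface birational to $X_L$. Then
\begin{enumerate}
\item every complete discrete valuation ring over which $Y_0$ can be smoothed contains $\cO_K$;
\item $Y_0$ does not lift together with its irreducible components to any complete local ring in which $p\neq0$.
\end{enumerate}
\end{thm*}

We deduce this from a general statement on smoothing parameters, for which we need the following notion.

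\begin{defn}\label{ideal}
Let $X$ be a deformation of a normal crossing surface over an Artinian local ring $A$. Its \emph{smoothing ideal} $\ft(X)\subset A$ is the annihilator of $\sO_X/\mathrm{Fitt}_2(\Omega^1_{X/A})$.
\end{defn}

If $X$ is singular and is, near its singular locus, smooth over $A[u,w]/(uw-\tau)$, then $\ft(X)=(\tau)$.

Vakil \cite{Vak} proved that every singularity of finite type over $\Z$ occurs on the deformation space of a smooth surface. We prove that for a degenerate surface the smoothing ideal can be prescribed at the same time.

\begin{thm*}[Theorem \ref{murphy}]
Let $k$ be an algebraically closed field of any characteristic. Let $S$ be an affine scheme of finite type over $\Z$, let $s\in S(k)$, and let $f$ be a function on $S$ vanishing at $s$. There is a projective $d$-semistable surface $X_0$ over $k$, with two components and ample canonical bundle, whose deformation space is smoothly equivalent to the germ $(S,s)$ in such a way that the smoothing ideal corresponds to $(f)$.
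\end{thm*}

Thus $X_0$ can be smoothed over a complete discrete valuation ring $R$ exactly when $S$ has an $R$-point through $s$ at which $f\ne0$. The smoothing can be taken semistable exactly when $f$ can be made a uniformizer (Corollary \ref{dvr}).

For the weight-monodromy conjecture it would be enough to solve Problem \ref{prob} with $Y_L$ merely dominating $X_L$. We do not know whether property (1) can always be reached in this way. Property (2) cannot.

\begin{prop*}[Proposition \ref{alter}]
For every $p$ there is a smooth projective surface over a $p$-adic field such that no strictly semistable model of a variety dominating it has property \textup{(2)}.
\end{prop*}

The conjecture itself is known for surfaces \cite{RZ}, so our examples restrict only the two methods above.

The proofs use three known techniques. Equations are encoded by point-line configurations, following von Staudt and Mn\"ev as in \cite{Vak}. Subvarieties are recorded by blowing them up, as in Liedtke--Satriano \cite{LS} and Achinger--Zdanowicz \cite{AZ}. The dimension is lowered by the costability argument of Horikawa \cite{Hor} and Ran \cite{Ran}. The new point is to add to the configuration a conic which degenerates along $f=0$, and to use this conic as a factor of the ambient space.

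In \S2 we construct an iterated blow-up and compute its deformation functor. In \S3 we cut it down to a surface and prove a criterion for smoothability which passes to other models. The examples are in \S4. Three general lemmas are placed in the Appendix.

\section{A deformation theorem for iterated blow-ups}\label{sec2}
Let $k$ be algebraically closed. Put $\Lambda=W(k)$ if $\mathrm{char}\,k>0$, and $\Lambda=k$ otherwise. Let $\Art$ be the category of Artinian local $\Lambda$-algebras with residue field $k$. A \emph{complete local ring} is always a Noetherian $\Lambda$-algebra with residue field $k$, and homomorphisms of such rings are local and $\Lambda$-linear. A subscript $0$ indicates the fiber over $k$. We write $\Def(V_0)$ for the functor on $\Art$ of isomorphism classes of flat deformations of $V_0$.

We fix $S,s,f$ as in the Introduction, and write
$$S=\Spec\Z[x_1,\dots,x_n]/(g_1,\dots,g_m).$$
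Let $\cO$ be the completed local ring of $S\otimes\Lambda$ at $s$.

\subsection{A configuration with a conic}
A \emph{configuration} consists of a finite set of point labels, a finite set of line labels, and a set of pairs (point label, line label), called incidences. A \emph{realization} over a local ring $A$ assigns to the labels points and lines of $\P^2_A$ satisfying these incidences. Different labels may receive the same point or line, and further incidences may hold. We abbreviate $(a:b:1)$ to $(a,b)$.

\begin{lem}\label{staudt}
There is a configuration with a realization over $\cO$ such that:
\begin{enumerate}
\item four of its points form the standard frame $(1:0:0)$, $(0:1:0)$, $(0,0)$, $(1,1)$, and a further one is $(f,1)$;
\item for $A\in\Art$, every realization over $A$ which has the same reduction to $k$, and in which the frame is standard, is induced by a unique homomorphism $\cO\to A$.
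\end{enumerate}
\end{lem}

\begin{proof}
We start with the frame. We may add the line joining two points with distinct reductions, or the intersection of two lines with distinct reductions. Such a step adds one label and two incidences, and does not change the set of realizations. In this way we obtain the two axes, the diagonal, the line at infinity, the point $(1:1:0)$, and the horizontal and vertical lines through any affine point already present.

Add $n$ point labels incident with the $x$-axis, realized over $k$ by $(x_i(s),0)$. Their realizations over $A$ are the points $(a_i,0)$, where $a_i$ is any lifting of $x_i(s)$.

Say that $a\in A$ is constructed if the point $(a,0)$ is present. Using horizontal lines, vertical lines and the diagonal, one passes from constructed elements $a,b$ to the point $(a,b)$, and back. The line through $(a,b)$ and $(1:1:0)$ meets the $x$-axis in $(a-b,0)$. The line through $(0,0)$ and $(1,b)$ meets the vertical line through $(a,0)$ in $(a,ab)$. These steps are allowed for all values of $a$ and $b$.

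As $0$ and $1$ are constructed, we can construct the value at $(a_1,\dots,a_n)$ of any integral polynomial. We do so for the $g_j$ and for a polynomial representing $f$, and we add the point $(f,1)$. Finally we require each point $(g_j,0)$ to be incident with the $y$-axis.
\end{proof}

Put $P_1=(0:1:0)$, $P_2=(0:0:1)$ and $P_3=(f:1:1)$. Fix $c\in\Lambda$ such that $c(1-c)$ is a unit. Let $Q_0\subset\P^2_k$ be the pair of lines $x(y-cz)=0$. The reductions of the $P_i$ are smooth points of $Q_0$. A conic which lifts $Q_0$ and contains the three $P_i$ has a unique equation of the form
\begin{equation}\label{conic}
x(\alpha x+y-\beta z)=\mu yz,\qquad \mu=f\cdot(\alpha f+1-\beta),
\end{equation}
with $\alpha$ and $\beta-c$ in the maximal ideal. Let
$$\cO'=\cO[[\alpha,\beta-c]],$$
and let $Q\subset\P^2_{\cO'}$ be the conic \eqref{conic}. In the coordinates $u=x-\mu z$, $w=\alpha x+y-\beta z+\mu\alpha z$ and $z$, its equation becomes
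\begin{equation}\label{node}
uw=\tau z^2,\qquad \tau=\mu(\beta-\mu\alpha)=(\text{unit})\cdot f.
\end{equation}

We enlarge the configuration by a label $q$, realized by $Q$, and by three incidences expressing that $P_i\in Q$. Denote by $\cP$ the set of point labels, by $\cC$ the set consisting of $q$ and the line labels, and by $I\subset\cP\times\cC$ the set of incidences. For a label $o$, let $C_o\subset\P^2_{\cO'}$ be the point, line or conic realizing it.

\subsection{The blow-ups}
Let $B$ be the projective space over $\cO'$ with one coordinate point $e_o$ for each label $o$ and one coordinate point $e_\iota$ for each $\iota\in I$. Let $\Gamma_o\subset B$ be the linear span of $e_o$ and of those $e_\iota$ for which $\iota$ involves $o$. Two distinct $\Gamma_o$ are disjoint unless their labels form an incidence $\iota$, in which case they meet in $e_\iota$. This separates the labels whose realizations coincide or meet accidentally.

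In $V=Q\times\P^2\times B$, the product being taken over $\cO'$, consider
$$Z_o=Q\times C_o\times\Gamma_o\quad(o\ne q),\qquad Z_q=\Delta\times\Gamma_q,$$
where $\Delta$ is the graph of the inclusion $Q\subset\P^2$. They all have codimension at least $2$. The $Z_a$ with $a\in\cP$ are pairwise disjoint, and so are the $Z_o$ with $o\in\cC$. For $a\in\cP$ and $o\in\cC$, the intersection $Z_a\cap Z_o$ is empty unless $\iota=(a,o)$ is an incidence. In that case it is $Q\times C_a\times\{e_\iota\}$ if $o\neq q$, and it is the section $(C_a,C_a,e_\iota)$ if $o=q$.

Let $T^1\to V$ be the blow-up along $\bigsqcup_{a\in\cP}Z_a$. For $o\in\cC$, let $Z^1_o\subset T^1$ be the strict transform of $Z_o$, that is, its blow-up along the intersections just listed. Let $T\to T^1$ be the blow-up along $\bigsqcup_{o\in\cC}Z_o^1$.

Above the smooth locus of $Q/\cO'$, all the schemes, centers and intersections involved are smooth over $\cO'$. Above $Q\setminus\{P_1,P_2,P_3\}$, they are all smooth over $Q$. These two open sets cover $Q$. Hence all centers are regularly embedded, the construction commutes with base change, and $T$ is flat and projective over $\cO'$. Moreover $T\to Q$ is smooth along the fiber over the node of $Q_0$, and $T$ is smooth over $\cO'$ at the other points of $T_0$. So $T_0$ is the union of two smooth varieties crossing transversally, one above each line of $Q_0$.

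\begin{thm}\label{defT}
The family $T$ induces an isomorphism of functors $\Spf\cO'\to\Def(T_0)$.
\end{thm}

\begin{proof}
Let $T'$ be a deformation of $T_0$ over $A\in\Art$. Call a morphism $\pi$ \emph{acyclic} if $R\pi_*\sO=\sO$. Projective bundles, blow-ups along regular embeddings \cite[VII, Lemme 3.5]{SGA6} and projections with fiber $Q_0$ are acyclic.

\smallskip
\textbf{Step 1: deforming the centers.}
The morphisms $T_0\to T_0^1\to V_0$ and the three projections of $V_0$ are acyclic. By Lemma \ref{push} and the rigidity of projective spaces, we obtain liftings
$$T'\to T'^1\to V'=Q'\times\P^2_A\times B_A,$$
where $Q'$ is a deformation of $Q_0$.

For $o\in\cP$ let $E_o\subset T_0^1$ be the exceptional divisor over $Z_{o,0}$. For $o\in\cC$ let $E_o\subset T_0$ be the exceptional divisor over $Z^1_{o,0}$. Each $E_o$ is a projective bundle of positive relative dimension with normal bundle $\sO(-1)$, and this bundle has no cohomology. Therefore $E_o$ lifts uniquely to a relative Cartier divisor $E'_o$ in $T'^1$, respectively in $T'$.

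The morphisms from $E_o$ to $C_{o,0}$, to $\Gamma_{o,0}$, to $Z_{o,0}$ and, for $o\in\cC$, to $Z^1_{o,0}$ are acyclic. By Lemma \ref{push}, $E_o'$ maps onto flat deformations
$$C'_o\subset\P^2_A,\qquad\Gamma'_o\subset B_A,\qquad Z'_o\subset V',\qquad Z'^1_o\subset T'^1$$
of these subschemes. In particular $\Gamma'_o$ is a linear subspace, and $C'_o$ is a point, a line or a conic.

\smallskip
\textbf{Step 2: the incidences persist.}
Let $\iota=(a,o)\in I$, and let $F$ be the inverse image of $E'_a$ in $E'_o$. Its special fiber is a nonempty Cartier divisor of $E_o$, because $E_a\cap Z^1_{o,0}$ is an exceptional divisor of $Z^1_{o,0}\to Z_{o,0}$. Since $F$ is locally defined by one equation in the flat scheme $E'_o$, it is faithfully flat over $A$.

Now $F$ maps into $C'_a\cap C'_o$ and into $\Gamma'_a\cap\Gamma'_o$. Each of these intersections has a reduced point as special fiber, so it has the form $\Spec A/J$. Faithful flatness of $F$ forces $J=0$. Thus $C'_a\subset C'_o$, and $\Gamma'_a\cap\Gamma'_o$ is an $A$-point lifting $e_\iota$.

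Choose a lifting of each $e_o$ in $\Gamma'_o$. After a change of coordinates on $B_A$ which is trivial over $k$, we then have $\Gamma'_o=\Gamma_o\otimes A$ for all $o$. A unique change of coordinates on $\P^2_A$ makes the frame standard. By Lemma \ref{staudt} and \eqref{conic}, there is a unique $\rho':\cO'\to A$ with $C'_o=C_o\otimes_{\rho'}A$ for all $o$.

\smallskip
\textbf{Step 3: reconstructing $T'$.}
The morphisms $E'_q\to Q'$ and $E'_q\to C'_q$ lift the same acyclic morphism $E_q\to Q_0$. By Lemma \ref{push} we may identify $Q'$ with $C'_q=Q\otimes A$ so that they coincide. Then $V'=V\otimes A$, and $Z'_o\subset Z_o\otimes A$ for all $o$. Both sides are flat with the same special fiber, so they are equal.

For $a\in\cP$, the ideal of $Z'_a$ maps into the ideal of $E'_a$. It generates this ideal over $k$, hence over $A$ by Nakayama's lemma. The universal property of the blow-up gives a morphism $T'^1\to T^1\otimes A$. Being a morphism of deformations, it is an isomorphism.

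For $o\in\cC$, the subschemes $Z'^1_o$ and $Z^1_o\otimes A$ agree outside the divisors $E'_a$. These divisors restrict to Cartier divisors on both subschemes, so their complement is schematically dense in both. Hence $Z'^1_o=Z^1_o\otimes A$. Repeating the previous argument for the second blow-up, we get $T'\simeq T\otimes_{\rho'}A$.

Finally, $\rho'$ depends only on the isomorphism class of $T'$, and the procedure applied to $T\otimes_{\rho'}A$ returns $\rho'$. This proves the theorem.
\end{proof}

\section{A criterion for smoothability}\label{sec3}
The components of $T_0$ are rational, and a change of model may destroy them. We therefore pass to a surface without rational curves. For this we use an auxiliary variety, which for $\ell=2$ below is the classical threefold of Igusa.

\begin{lem}\label{M}
There is a smooth projective $\Lambda$-scheme $M$ of relative dimension at least $3$, with connected fibers, such that $H^1(M_0,\sO)=H^2(M_0,\sO)=0$, the functor $\Def(M_0)$ is formally smooth, and no geometric fiber of $M$ contains a rational curve.
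\end{lem}

\begin{proof}
Let $\ell=2$ if $\mathrm{char}\,k\ne2$, and $\ell=3$ otherwise. Take an elliptic curve $E/\Lambda$ with an automorphism $\zeta$ of order $\ell$; for $\ell=3$ one may take $y^2+y=x^3$. Let $\sigma$ be the translation by a point of order $\ell$ fixed by $\zeta$.

Put $G=(\Z/\ell)^2$. For each of the $\ell+1$ subgroups $H\subset G$ of order $\ell$, let $G$ act on a copy $E_H$ of $E$ through an isomorphism $G\simeq\langle\zeta\rangle\times\langle\sigma\rangle$ which takes $H$ to $\langle\sigma\rangle$. Every nonzero element of $G$ acts on some factor by a nonzero translation. So $G$ acts freely on $\prod_H E_H$, and we let $M$ be the quotient. Its fibers are \'etale quotients of abelian varieties, and thus contain no rational curves.

The group $G$ acts on $H^1(E_{H,0},\sO)$ and on the vector fields of $E_{H,0}$ through the same character $\chi_H$, whose kernel is $H$. Neither $\chi_H$ nor $\chi_H\chi_{H'}$ with $H\ne H'$ is trivial. This gives the two vanishing statements. It also shows that the tangent space of $\Def(M_0)$ is $\bigoplus_HH^1(E_{H,0},T_{E_{H,0}})^G$. For $\ell=3$ this space is zero. For $\ell=2$ it is the tangent space of the family obtained by deforming the three factors. In both cases a family over a formally smooth $\Lambda$-algebra has bijective Kodaira--Spencer map, so $\Def(M_0)$ is formally smooth.
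\end{proof}

Put $U=T\times_\Lambda M$ and $N=\dim U_0$. The scheme $U_0$ is a reduced local complete intersection, with dualizing sheaf $\omega$. Choose a relatively ample line bundle $\sL$ on $U$ such that
\begin{enumerate}
\item[(a)] $H^i(U_0,\sF\otimes\sL_0^j)=0$ for $i,j\geq1$ and $\sF\in\{\sO,\ \omega,\ \Omega^1_{U_0}\otimes\omega\}$;
\item[(b)] $\omega\otimes\sL_0$ is ample;
\item[(c)] $\sL_0$ is the $d$-th power of a very ample bundle, for some $d\geq\dim M_0$.
\end{enumerate}
Let $X_0\subset U_0$ be the zero scheme of $r=N-2$ general sections of $\sL_0$. By (a) these sections lift to $U$. Let $X/\cO$ be the zero scheme of the liftings, restricted to $\alpha=0$, $\beta=c$.

By Bertini's theorem the sections cut the two components of $U_0$, and their intersection, transversally. Hence $X_0$ is the union of two smooth irreducible surfaces meeting transversally along a smooth curve. Each surface maps onto a line of $Q_0$. The curve is the fiber over the node, so its two normal bundles are trivial and $X_0$ is $d$-semistable. By (b), the canonical bundle of $X_0$ is ample. Transversality also gives the following.
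\begin{equation}\label{local}
\parbox{0.85\textwidth}{Any flat deformation of $X_0$ inside a deformation $T_A\times M_A$ of $U_0$ is smooth over $Q_A$ along the double curve, and smooth over $A$ at the other points of $X_0$.}
\end{equation}
The same holds for $X/\cO$.

We claim that $X$ is finite over $M\otimes\cO$, so that its geometric fibers contain no rational curves. By properness it suffices to check this over $k$. Let $Z\subset U_0$ be closed, and let $e\geq1$ be the maximal dimension of its fibers over $M_0$. By (c), the sections of $\sL_0$ vanishing on a given variety of positive dimension form a subspace of codimension greater than $\dim M_0$. Each fiber of $Z$ has finitely many components. So, by a dimension count, a general section vanishes on no $e$-dimensional component of any fiber. Each of our sections thus lowers the maximal fiber dimension as long as it is positive. Since $r\geq\dim T_0$, the claim follows.

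\begin{thm}\label{murphy}
Let $D$ be the deformation functor of the pair $X_0\subset U_0$. There are formally smooth morphisms
$$\Def(X_0)\longleftarrow D\longrightarrow\Spf\cO.$$
If an element of $D(A)$ has images $X_A$ and $\rho:\cO\to A$, then $\ft(X_A)=(\rho(f))$.
\end{thm}

\begin{proof}
Let $\sI$ be the ideal of $X_0$. Its Koszul resolution has as $j$-th term a sum of copies of $\sL_0^{-j}$, for $1\le j\le r$. The group $\Ext^{j+1}(\Omega^1_{U_0},\sL_0^{-j})$ is dual to $H^{N-1-j}(U_0,\Omega^1_{U_0}\otimes\omega\otimes\sL_0^j)$. This vanishes by (a), because $N-1-j\geq1$. Hence
$$\Ext^2(\Omega^1_{U_0},\sI)=0,$$
and $D\to\Def(X_0)$ is formally smooth by Lemma \ref{costable}.

Next consider $D\to\Def(U_0)$. We have $R\Gamma(T_0,\sO)=k$, so $H^1(U_0,\sO)=H^2(U_0,\sO)=0$ by Lemma \ref{M}. Therefore $\sL_0$ lifts to every deformation $U_A$, uniquely up to isomorphism. For $2\leq j\leq r$ we have $H^j(U_0,\sL_0^{1-j})=0$ by (a) and duality. The Koszul resolution now gives $H^1(U_0,\sI\otimes\sL_0)=0$.

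It follows that, for a flat deformation $X_A\subset U_A$, the $r$ equations of $X_0$ lift to sections of $\sL_A$ vanishing on $X_A$. By Nakayama's lemma they define $X_A$. By (a) they extend to any further deformation of $U_A$, where they define a flat subscheme. Thus $D\to\Def(U_0)$ is formally smooth.

Lemma \ref{push} applies to both projections of $U_0=T_0\times M_0$. So every deformation of $U_0$ is canonically a product, and Theorem \ref{defT} gives
$$\Def(U_0)=\Spf\cO'\times\Def(M_0).$$
This functor is formally smooth over $\Spf\cO$. The formula for $\ft(X_A)$ follows from \eqref{local} and \eqref{node}.
\end{proof}

We now extend the obstruction to schemes lying over $X_0$.

\begin{thm}\label{criterion}
Let $\pi:Y_0\to X_0$ be a proper morphism with $\pi_*\sO=\sO$ and $R^1\pi_*\sO=0$. Let $Y$ be a flat proper scheme over a complete local ring $A$, with special fiber $Y_0$. Then there is a homomorphism $\rho:\cO\to A$ with the following properties.
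\begin{enumerate}
\item If $Y$ is irreducible, then $\rho(f)\neq0$.
\item If every irreducible component of $Y_0$, with its reduced structure, lifts to a closed subscheme of $Y$ flat over $A$, then $\rho(f)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $A_n=A/\mathfrak m_A^{n+1}$. By Lemma \ref{push}, the schemes $Y\otimes A_n$ map compatibly to deformations $X_n$ of $X_0$. By Lemma \ref{costable}, these embed compatibly in deformations $U_n$ of $U_0$. Each $U_n$ maps canonically to a deformation of $T_0$. The proof of Theorem \ref{defT} then yields compatible homomorphisms $\cO'\to A_n$ and compatible morphisms $Y\otimes A_n\to Q\otimes A_n$.

Let $\rho:\cO\to\cO'\to A$ be the resulting homomorphism. Since $Y$ is proper, the morphisms come from a morphism $h:Y\to Q\otimes A$ \cite[Th\'eor\`eme 5.4.1]{EGA3}. Its special fiber $Y_0\to X_0\to Q_0$ is surjective.

If $\rho(f)=0$, then $Q\otimes A$ is the union of the lines $u=0$ and $w=0$, by \eqref{node}. An irreducible $Y$ would map into one of them, which contradicts this surjectivity. This proves (1).

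For (2), take a component of $Y_0$ mapping onto the line $u=0$, and let $Y^1\subset Y$ be its flat lifting. The zero scheme $F$ of $h^*w$ on $Y^1$ has as special fiber a nonempty Cartier divisor, which maps to the node. At a point of this divisor, $F$ is flat over $A$ and $h^*z$ does not vanish. Equation \eqref{node} shows that $\tau=0$ in the local ring of $F$ at that point. Hence $\tau=0$ in $A$, that is, $\rho(f)=0$.
\end{proof}

By a \emph{smoothing} over a complete discrete valuation ring $R$ we mean a flat proper $R$-scheme with the given special fiber and with smooth generic fiber. If the special fiber is connected and reduced, then the total space is irreducible.

\begin{cor}\label{dvr}
The surface $X_0$ has a smoothing over $R$ if and only if there is a homomorphism $\rho:\cO\to R$ with $\rho(f)\ne0$. It has a semistable smoothing over $R$ if and only if there is one for which $\rho(f)$ is a uniformizer.
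\end{cor}

\begin{proof}
Given $\rho$, the family $X\otimes_\rho R$ has the required properties by \eqref{local} and \eqref{node}. Conversely, apply Theorem \ref{criterion} with $\pi=\mathrm{id}$ to a smoothing $Y$. If $Y$ is semistable, then $\ft(Y\otimes R/\mathfrak m_R^2)$ is the maximal ideal. So $\rho(f)$ is a uniformizer by Theorem \ref{murphy}.
\end{proof}

\section{Examples}\label{sec4}
\subsection{Special fibers which remember a $p$-adic field}

\begin{thm}\label{main}
Let $K$ be a finite extension of $\Q_p$. There are a finite unramified extension $K'/K$ and a projective strictly semistable family of surfaces $X/\cO_{K'}$, with ample canonical bundle, having the following property.

Let $L/K'$ be a finite extension, and let $Y$ be a regular integral proper $\cO_L$-scheme birational to $X\otimes\cO_L$. Let $Y_0$ be its special fiber over an algebraically closed field $k$ containing the residue field of $L$.
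\begin{enumerate}
\item If $Y_0$ is the special fiber of an irreducible flat proper scheme over a complete discrete valuation ring $R$, then $\cO_K$ embeds in $R$. This applies to every smoothing of $Y_0$. In particular $Y_0$ has no smoothing over $k[[t]]$.
\item Let $A$ be a complete local ring in which $p\neq0$. Then $Y_0$ has no flat proper lifting over $A$ to which all its irreducible components lift as flat closed subschemes.
\end{enumerate}
\end{thm}

\begin{proof}
Write $K$ as the completion of a number field $F$ at a prime $\mathfrak p$. Take $S=\Spec\cO_F$, a point $s\in S(\overline\F_p)$ above $\mathfrak p$, and $f\in\mathfrak p\setminus\mathfrak p^2$. Then $\cO$ is the ring of integers of the completed maximal unramified extension of $K$, and $f$ is a uniformizer of it.

The configuration of Lemma \ref{staudt} is realized over $\cO_K$. The remaining choices are the constant $c$, the scheme $M$, the bundle $\sL$, and $r$ sections subject only to conditions on their reductions. All of them can be made over $\cO_{K'}$ for a finite unramified extension $K'$. We obtain a projective family $X/\cO_{K'}$ with ample canonical bundle. It is strictly semistable by \eqref{local} and \eqref{node}. For any $k$ as in the statement, its base change is an instance of the construction of \S\ref{sec3} over $k$, for which $\cO$ is again a discrete valuation ring containing $\cO_K$, with uniformizer $f$.

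We check the hypotheses of Lemma \ref{models} for $X\otimes\cO_L$. Its geometric fibers contain no rational curves. The two-dimensional scheme $Q\otimes\cO_L$ is regular except possibly at the node, where it has a singularity of type $A_{e-1}$ with $e=e(L/K')$. Let $\widetilde Q$ be its minimal resolution. Since $X\to Q$ is smooth above the node, $\widetilde X=X\times_Q\widetilde Q$ is regular. Since the singularity is rational, the morphism $g:\widetilde X\to X\otimes\cO_L$ satisfies $Rg_*\sO=\sO$.

Lemma \ref{models} now gives a proper morphism $\pi:Y_0\to X_0$ with $R\pi_*\sO=\sO$, so Theorem \ref{criterion} applies. In case (1) we obtain $\rho:\cO\to R$ with $\rho(f)\neq0$, and such a homomorphism is injective. Note that $H^0(Y_0,\sO)=k$. So the generic fiber of any smoothing of $Y_0$ is connected, and its total space is irreducible. In case (2) we would obtain $\rho:\cO\to A$ with $\rho(f)=0$. This is impossible, because $f$ divides $p$.
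\end{proof}

\begin{rmk}
For $K=\Q_p$ the datum is simply $(S,f)=(\Spec\Z,p)$. The configuration then adds $1$ to itself $p$ times, and the conic passes through three points which are collinear exactly when $p=0$.
\end{rmk}

\subsection{Other smoothing parameters}
Theorem \ref{murphy} and Corollary \ref{dvr} give many further examples. In each of the following, $s$ is the origin.
\begin{enumerate}
\item Take $S=\Spec\Z[x]$ and $f=x^m$ with $m\geq2$. Over any algebraically closed field, including $\mathbb C$, we get a projective $d$-semistable surface which is smoothable over every $R$, but has no semistable smoothing.
\item Take $S=\Spec\Z[x]/(px)$ and $f=x$, with $\mathrm{char}\,k=p$. Then $X_0$ has a semistable smoothing over $k[[t]]$, and it lifts to $W(k)$ together with its components. Nevertheless it has no smoothing in mixed characteristic. This is the opposite of the behavior in Theorem \ref{main}.
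\item Take $S=\Spec\Z[x]/(x^m)$ and $f=x$, with $m\geq 2$. Then $X_0$ has a deformation over $k[t]/(t^n)$ with smoothing ideal $(t)$ exactly when $n\leq m$.
\end{enumerate}

\subsection{Dominant maps}
Van Dobben de Bruyn \cite[Theorem 1]{vDdB} constructed a smooth projective surface $\Sigma$ over $\overline\F_p$ such that no smooth proper variety dominating $\Sigma$ lifts to characteristic zero. We place $\Sigma$ in a special fiber by the blow-up construction of Sheng--Shentu \cite[\S4]{SS}, and then remove the rational curves as in \S\ref{sec3}.

\begin{prop}\label{alter}
For every $p$ there are a finite unramified extension $K/\Q_p$ and a projective strictly semistable family of surfaces $X/\cO_K$ with the following property. If $L/K$ is finite and $Y/\cO_L$ is an integral strictly semistable family whose generic fiber rationally dominates $X_L$, then some irreducible component of $Y_0$ does not lift to characteristic zero.
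\end{prop}

\begin{proof}
Choose $K$ so that $\Sigma$ embeds in $\P^n$ over the residue field, with $n\geq3$. The blow-up $T$ of $\P^n_{\cO_K}$ along $\Sigma$ is strictly semistable. Its exceptional divisor $E$ is a projective bundle over $\Sigma$.

After enlarging $K$, cut $T\times M$ by $r=n+\dim M_0-2$ general sections of a sufficiently ample bundle. The arguments at the beginning of \S\ref{sec3} show that the resulting family $X$ is strictly semistable and finite over $M$. The fibers of $E\times M_0\to\Sigma$ have dimension $r$, so each of them meets $X_0$. Hence one component of $X_0$ surjects onto $\Sigma$.

The scheme $Y$ is regular, and the fibers of $X$ contain no rational curves. As in the proof of Lemma \ref{models}, the dominant map extends to a morphism $Y\to X\otimes\cO_L$, which is surjective. So some component of $Y_0$ dominates $\Sigma$. This component is smooth and proper, and therefore does not lift.
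\end{proof}

\appendix
\section{Preliminaries on deformations and models}
The statements of this appendix are essentially known. We give them in the form used above.

\begin{lem}\label{push}
Let $\pi:Y_0\to X_0$ be a proper morphism of $k$-schemes of finite type, with $\pi_*\sO=\sO$ and $R^1\pi_*\sO=0$. Let $Y$ be a deformation of $Y_0$ over $A\in\Art$.
\begin{enumerate}
\item The ringed space $X=(|X_0|,\pi_*\sO_Y)$ is a deformation of $X_0$, and $\pi$ lifts to $Y\to X$. This construction commutes with base change in $\Art$.
\item Suppose that $X_0$ is closed in $V_0$, and that $Y_0\to V_0$ lifts to a morphism from $Y$ to a deformation $V$ of $V_0$. Then this morphism factors through a closed immersion $X\to V$, which is an isomorphism if $X_0=V_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the theorem of Cynk--van Straten \cite[Theorem 3.1]{CvS}. Indeed, induction on length gives $R^1\pi_*(\sO_Y\otimes_AN)=0$ for every finite $A$-module $N$. So the functor $N\mapsto\pi_*(\sO_Y\otimes_AN)$ is exact and equals $\pi_*\sO_Y\otimes_AN$. This gives flatness and base change.

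In (2), the factorization is given by $\sO_V\to\pi_*\sO_Y$. This map is surjective by Nakayama's lemma. If $X_0=V_0$, it is bijective by flatness.
\end{proof}

\begin{lem}[cf.\ \cite{Hor}, \cite{Ran}]\label{costable}
Let $U_0$ be a reduced local complete intersection over $k$, and let $X_0\subset U_0$ be a closed subscheme with ideal $\sI$. Assume that $\Ext^2(\Omega^1_{U_0},\sI)=0$. Let $A'\to A$ be a surjection in $\Art$, let $X_A\subset U_A$ be a deformation of the pair, and let $X_{A'}$ be a deformation extending $X_A$. Then the embedding extends to an embedding of $X_{A'}$ in some deformation $U_{A'}$ extending $U_A$.
\end{lem}

\begin{proof}
We may assume that the kernel of $A'\to A$ is isomorphic to $k$. The cotangent complex of $U_0$ is $\Omega^1_{U_0}$. By hypothesis, the map
$$\gamma^i:\Ext^i(\Omega^1_{U_0},\sO_{U_0})\to\Ext^i(\Omega^1_{U_0},\sO_{X_0})$$
is surjective for $i=1$ and injective for $i=2$.

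We use the obstruction theory of \cite[III.2.1--2.2]{Ill}. By functoriality, $\gamma^2$ sends the obstruction to extending $U_A$ to the image of the obstruction to extending $X_A$. The latter is zero, so some $U_{A'}$ exists. The obstruction to extending the embedding to a morphism $X_{A'}\to U_{A'}$ lies in the target of $\gamma^1$. Changing $U_{A'}$ by a class $\xi$ changes this obstruction by $\pm\gamma^1(\xi)$, so we can make it vanish. The resulting morphism is a closed immersion by Nakayama's lemma.
\end{proof}

\begin{lem}\label{models}
Let $X$ be an integral flat projective scheme of relative dimension two over the ring of integers of a $p$-adic field. Assume that its geometric fibers contain no rational curves, and that there is a proper birational morphism $g:\widetilde X\to X$ with $\widetilde X$ regular and $Rg_*\sO=\sO$. Let $Y$ be a regular integral proper scheme over the same base, birational to $X$. Then the birational map is a morphism $\pi:Y\to X$, and $R\pi_*\sO=\sO$. The same equality holds for the induced morphism of geometric special fibers.
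\end{lem}

\begin{proof}
A rational section of a proper morphism to a regular integral Noetherian scheme extends to a section if no geometric fiber contains a rational curve \cite[Proposition 6.2]{GLL}. Applied to $X\times Y\to Y$, this gives $\pi$.

On a regular excellent threefold, any nonzero ideal becomes invertible after finitely many blow-ups along regular centers \cite[Proposition 4.4]{CP}. Any proper birational morphism is dominated by the blow-up of an ideal. Hence there is a composition $X_1\to\widetilde X$ of such blow-ups with a birational morphism $X_1\to Y$. In the same way, there is a composition $Y_1\to Y$ of such blow-ups which factors through $X_1$.

Blow-ups along regular centers do not change the direct images of the structure sheaf on $X$. So the identity of $R^i\pi_*\sO_Y$ factors through $R^ig_*\sO_{\widetilde X}$, which is zero for $i>0$. Moreover $X$ is normal, since $g_*\sO=\sO$, and so $\pi_*\sO=\sO$. The last assertion follows by derived base change, as $X$ and $Y$ are flat.
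\end{proof}

\end{document}
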